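\documentclass[11pt, reqno]{amsart}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathbb O}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\KP}{\mathbb{KP}}
\newcommand{\KH}{\mathbb{KH}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\CaP}{\mathbb{OP}^2}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Rc}{\mathcal{R}}

\title{Liebmann's theorems in projective spaces}
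\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 53C24, 53C35}
\keywords{Constant mean curvature, convex hypersurface, geodesic sphere, rank one symmetric space}

\begin{document}
\begin{abstract}\noindent
We prove that closed convex hypersurfaces of constant mean curvature in complex, quaternionic and octonionic projective spaces are geodesic spheres. We also show that, in each of these spaces, the corresponding statement for the Gauss--Kronecker curvature is false.
\end{abstract}
\maketitle

\section{Introduction}

A hypersurface of a Riemannian manifold is called \emph{convex} if its shape operator $S$ is positive semidefinite, and \emph{strictly convex} if $S$ is positive definite. Its mean curvature is $H=\tr S$ and its Gauss--Kronecker curvature is $\det S$. All our hypersurfaces are smooth, connected, immersed and equipped with a unit normal field. Two classical theorems of Liebmann \cite{Li99,Li00} state that a closed strictly convex surface in $\RR^3$ is a round sphere if either $H$ or $\det S$ is constant.

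This paper decides both statements in the compact rank one symmetric spaces of nonconstant curvature. The first one remains true, and the second one does not.

\begin{mainthm}
Let $M$ be one of the spaces $\CP^n$, $\HP^n$, with $n\geq2$, or $\CaP$, scaled to have sectional curvature in $[1,4]$.
\begin{enumerate}[\rm(a)]
\item Every closed convex hypersurface of $M$ with constant mean curvature is a geodesic sphere of radius at most $\pi/4$. The same holds if convexity is replaced by the weaker condition that the induced metric has sectional curvature at least $1$.
\item There are closed, embedded, strictly convex hypersurfaces of $M$ with constant Gauss--Kronecker curvature that are not geodesic spheres.
\end{enumerate}
\end{mainthm}

Part (a) comes from an integral estimate that holds without any assumption on the constancy of $H$, see Theorem~\ref{T:proj}. Its curvature hypothesis cannot be relaxed to positivity, see Remark~\ref{R:sharp}. The examples in (b) branch off the geodesic spheres at infinitely many radii $r_1<r_2<\dots<\pi/4$.

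The method also applies to the dual hyperbolic spaces, but there our result is only partial. Theorem~\ref{T:hyp} gives the conclusion of (a) when all principal curvatures are at least the number $\lambda_0<2$ of Table~\ref{Tab}. We do not settle the case of arbitrary convex hypersurfaces in those spaces.

\renewcommand{\arraystretch}{2}
\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$\KK$ & $d$ & $m$ & $\cos 2r_1$ in $\KP^n$ & $\lambda_0^2$ in $\KH^n$\\
\hline\hline
$\CC$ & $2n-1$ & $1$ & $\frac{1}{2n+2}$ & $1+\frac{7}{2n-1}$\\
\hline
$\HH$ & $4n-1$ & $3$ & $\frac{3}{4n+4}$ & $1+\frac{15}{4n-1}$\\
\hline
$\OO$ & $15$ & $7$ & $\frac{7}{24}$ & $\frac{46}{15}$\\
\hline
\end{tabular}
\caption{The constants of this paper. Here $d$ is the dimension of a hypersurface, $m=\dim_\RR\KK-1$, $r_1$ is the first radius in Theorem~\ref{T:gauss}, and $\lambda_0$ is the bound in Theorem~\ref{T:hyp}.}
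\label{Tab}
\end{table}

In spaces of constant curvature the subject is well understood. Liebmann's theorems hold in every dimension, as follows from the Minkowski formulas, see Hsiung \cite{Hs54}. Alexandrov \cite{Al62} replaced convexity by embeddedness using reflections, and Montiel and Ros \cite{MR91} treated all the higher order mean curvatures in Euclidean space, hyperbolic space and the open hemisphere. Nomizu and Smyth \cite{NS69} gave a different argument for nonnegatively curved hypersurfaces of constant mean curvature, based on the Codazzi equation.

Each of these proofs ends by showing that the hypersurface is umbilical, or that it is symmetric under reflections. The other rank one symmetric spaces have neither umbilical hypersurfaces nor reflections in hypersurfaces, and their geodesic spheres have two distinct principal curvatures. Whether these spheres obey a theorem of Alexandrov type is a long-standing question. The characterizations that we know of need extra assumptions. Lawson \cite{La70} considered minimal hypersurfaces of $\CP^n$ and $\HP^n$ with small second fundamental form. Okumura \cite{Ok78} considered constant mean curvature in $\CP^n$, again under upper bounds on the second fundamental form, and Kon \cite{Ko80} considered minimal hypersurfaces of $\CP^n$ with a lower bound on the sectional curvature. Miquel \cite{Mi94} and Wang \cite{Wa17} obtained theorems of Alexandrov type in complex space forms for Hopf hypersurfaces, for which the Reeb vector is assumed to be principal. The isoperimetric problem in the hyperbolic spaces, which concerns minimizers rather than critical points, is treated in a recent preprint of Kalaj \cite{Ka26}. To our knowledge, neither part of the Main Theorem was known, even for $\CP^2$.

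Our approach takes its starting point from the classification of polar foliations on $\CaP$ by Dom\'inguez-V\'azquez, Mendes and Radeschi \cite{DMR26}. Lacking a Hopf fibration over $\CaP$, they record the focal points of a leaf in the quadratic pencil
\[
c^2\id-cS-C,
\]
where $C$ comes from the projection onto the $4$-eigenspace of the normal Jacobi operator. In their setting the leaf space prescribes the roots of the pencil. Trace identities and a one-sided estimate then force a focal leaf to be totally geodesic.

For a hypersurface of constant mean curvature only one trace is prescribed. This is still enough to select a value of $c$, the one at which the pencil is traceless. We show that the pencil, evaluated at any fixed $c$, satisfies the Codazzi equation up to an error that is \emph{linear in the pencil itself}. The error is expressed through a Clifford module structure, so it can be estimated for all three division algebras at once. In place of the AM--GM inequality used in \cite{DMR26} we apply a Bochner formula, as in \cite{NS69}. In $\KP^n$ the curvature term beats the error as soon as $H>0$. Hence the pencil vanishes, and the focal set is a point.

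Section~\ref{S:prelim} collects the background material. Section~\ref{S:pencil} introduces the pencil and proves the integral inequality on which everything else about mean curvature rests. In Section~\ref{S:cmc} we derive part (a) of the Main Theorem (Theorem~\ref{T:proj}) and its hyperbolic counterpart (Theorem~\ref{T:hyp}). Part (b) is proved in Section~\ref{S:gauss} (Theorem~\ref{T:gauss}).

\section{Preliminaries}\label{S:prelim}

\subsection{The Riemannian geometry of rank one symmetric spaces}\label{S:geom}
For the facts recalled here see \cite[Chapter 3]{Be78} and, for the Cayley plane, \cite[\S 2.1]{DMR26}. Let $\KK\in\{\CC,\HH,\OO\}$ and $n\geq 2$, with $n=2$ if $\KK=\OO$. Let $M$ be either the projective space $\KP^n$, with curvature in $[1,4]$, or the hyperbolic space $\KH^n$, with curvature in $[-4,-1]$. Put $\epsilon=1$ in the first case and $\epsilon=-1$ in the second, and set
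\[
m=\dim_\RR\KK-1,\qquad d=\dim M-1>m.
\]
We write $P_V$ for the orthogonal projection onto a subspace $V$. Norms of tensors are Hilbert--Schmidt norms.

Every unit vector $x\in T_pM$ lies in a unique $\KK$-line $\ell(x)$, of real dimension $m+1$. One can identify $T_pM$ with $\KK\oplus\KK^{n-1}$ in such a way that $x=(1,0)$, $\ell(x)=\KK\oplus0$, and every $\KK$-line is either orthogonal to $\ell(x)$ or a graph
\begin{equation}\label{E:graph}
\{(a,wa):a\in\KK\},\qquad w\in\KK^{n-1}.
\end{equation}
We split $x^\perp=E_1\oplus E_4$, where $E_1=\ell(x)^\perp$ and $E_4=\ell(x)\cap x^\perp$, and we put $C_x=P_{E_4}$. The curvature tensor $R$ of $M$ satisfies $R(\cdot,x)x=\epsilon(\id+3C_x)$ on $x^\perp$. In particular, for orthonormal $x,y$,
\begin{equation}\label{E:sec}
\sec_M(x,y)=\epsilon\bigl(1+3|P_{\ell(x)}y|^2\bigr).
\end{equation}

Define $B$ by
\[
R(y,w)x=\epsilon\bigl(\langle w,x\rangle y-\langle y,x\rangle w+3B(y,w)x\bigr).
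\]
Then $B$ is a parallel tensor with the symmetries of a curvature tensor, and $B(y,x)x=C_xy$ for unit $x$. Given such an $x$ and $u\in x^\perp$, we let
\[
D_u\colon x^\perp\to x^\perp,\qquad D_uy=P_{x^\perp}\bigl(B(y,u)x+B(y,x)u\bigr).
\]
Thus $D_u$ is the derivative of $x\mapsto C_x$ in the direction $u$, compressed to $x^\perp$. It is self-adjoint and depends linearly on $u$.

\begin{lemma}\label{L:alg}
Let $x$ be a unit vector and let $z_1,\dots,z_m$ be an orthonormal basis of $E_4$.
\begin{enumerate}[\rm(1)]
\item For every unit vector $y$ one has $\tr(P_{\ell(x)}P_{\ell(y)})=(m+1)|P_{\ell(x)}y|^2$.
\item If $u\in E_4$ then $D_u=0$. Moreover, there are anticommuting orthogonal complex structures $J_1,\dots,J_m$ on $E_1$ such that, for all $u,y\in E_1$,
\[
D_uz_\alpha=J_\alpha u,\qquad D_uy=\sum_{\alpha=1}^m\langle J_\alpha u,y\rangle z_\alpha .
\]
In particular, $\tr D_u=0$ and $|D_u|^2=2m|P_{E_1}u|^2$ for every $u\in x^\perp$.
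\item For $y,w\in x^\perp$ one has $R(y,w)x=\epsilon(D_wy-D_yw)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\ell(y)\perp\ell(x)$, both sides vanish. Otherwise $\ell(y)$ is a graph \eqref{E:graph}, and $|P_{\ell(x)}y'|^2=(1+|w|^2)^{-1}$ for every unit $y'\in\ell(y)$. Sum over an orthonormal basis of $\ell(y)$.

(2) Let $u\in x^\perp$ be a unit vector and $x(t)=\cos t\,x+\sin t\,u$. We have $C_{x(t)}=P_{\ell(x(t))}-P_{\RR x(t)}$, and the derivative at $t=0$ of the last term compresses to zero on $x^\perp$. So $D_u$ is the compression of the derivative of $P_{\ell(x(t))}$. If $u\in E_4$, the line $\ell(x(t))$ is constant. If $u\in E_1=\KK^{n-1}$, it is the graph of $(\tan t)L$, where $L\colon\KK\to\KK^{n-1}$ is the map $La=ua$. The derivative of the projection onto this graph is the self-adjoint operator that equals $L$ on $\KK$ and $L^*$ on $\KK^{n-1}$. This gives the formulas with $J_\alpha u=uz_\alpha$. Right multiplications by orthonormal imaginary elements of $\KK$ are anticommuting orthogonal complex structures.

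(3) The Bianchi identity gives $B(y,x)w-B(w,x)y=B(y,w)x$, and this vector is orthogonal to $x$. Therefore $D_wy-D_yw=3B(y,w)x=\epsilon R(y,w)x$.
\end{proof}

\subsection{Hypersurfaces}
Let $\Sigma$ be a hypersurface of $M$ with unit normal $\nu$. We denote the connections of $M$ and $\Sigma$ by $\bar\nabla$ and $\nabla$. We use the convention $SX=\bar\nabla_X\nu$, so that small geodesic spheres are convex for the outward normal. From now on the objects of \S\ref{S:geom} are taken with $x=\nu$, and we write $C=C_\nu$. Thus $T\Sigma=E_1\oplus E_4$.

For orthonormal tangent vectors $X,Y$, the Gauss equation reads
\begin{equation}\label{E:Gauss}
\sec_\Sigma(X,Y)=\sec_M(X,Y)+\langle SX,X\rangle\langle SY,Y\rangle-\langle SX,Y\rangle^2 .
\end{equation}
In particular, a convex hypersurface of $\KP^n$ has $\sec_\Sigma\geq1$. By Lemma~\ref{L:alg}(3), the Codazzi equation becomes
\begin{equation}\label{E:Codazzi}
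(\nabla_XS)Y-(\nabla_YS)X=R(X,Y)\nu=\epsilon(D_YX-D_XY).
\end{equation}
Finally, we differentiate $CY=B(Y,\nu)\nu$. Since $B$ is parallel and $B(\nu,\nu)=0$, we get
\begin{equation}\label{E:nablaC}
\nabla_XC=D_{SX}.
\end{equation}

\subsection{A Bochner formula}
Let $Q$ be a smooth field of self-adjoint endomorphisms of $T\Sigma$. At a point, take an orthonormal basis $e_1,\dots,e_d$ with $Qe_i=\mu_ie_i$, and put
\[
\Rc(Q)=\sum_{i<j}\sec_\Sigma(e_i,e_j)\,(\mu_i-\mu_j)^2 .
\]
Since $\sum_{i<j}(\mu_i-\mu_j)^2=d|Q|^2-(\tr Q)^2$, we have
\begin{equation}\label{E:lowerR}
\Rc(Q)\geq\kappa\bigl(d|Q|^2-(\tr Q)^2\bigr)\qquad\text{wherever }\sec_\Sigma\geq\kappa .
\end{equation}
The next identity is standard, cf.\ \cite{BE69}. We include the short proof to fix the signs.

\begin{lemma}\label{L:Bochner}
If $\Sigma$ is closed, then
\[
\int_\Sigma\Rc(Q)=\int_\Sigma\Bigl(|\diver Q|^2-\sum_{i,j,k}\nabla_iQ_{jk}\,\nabla_jQ_{ik}\Bigr).
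\]
\end{lemma}

\begin{proof}
The vector field with components $\sum_{j,k}(Q_{jk}\nabla_jQ_{ik}-Q_{ik}\nabla_jQ_{jk})$ has divergence
\[
\sum_{i,j,k}\nabla_iQ_{jk}\nabla_jQ_{ik}-|\diver Q|^2+\sum_{i,j,k}Q_{jk}(\nabla_i\nabla_j-\nabla_j\nabla_i)Q_{ik}.
\]
By the Ricci identity, the last sum equals $\sum_{i,j}\mu_j(\mu_j-\mu_i)\sec_\Sigma(e_i,e_j)=\Rc(Q)$. Now integrate.
\end{proof}

\subsection{Bifurcation from a simple eigenvalue}\label{S:CR}
In Section~\ref{S:gauss} we need the following theorem of Crandall and Rabinowitz \cite[Theorem~1.7]{CR71}. Let $\mathcal X,\mathcal Y$ be Banach spaces. Let $\Psi$ be a smooth map from a neighbourhood of $(r_*,0)\in\RR\times\mathcal X$ to $\mathcal Y$ with $\Psi(r,0)=0$ for all $r$, and put $L_r=\partial_u\Psi(r,0)$. Assume that:
\begin{itemize}
\item the kernel of $L_{r_*}$ is spanned by a nonzero vector $\phi$, and its range has codimension one;
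\item the vector $\frac{d}{dr}\big|_{r=r_*}L_r\phi$ is not in the range of $L_{r_*}$.
\end{itemize}
Then there is a continuous curve $(r(s),u(s))$ of zeros of $\Psi$, defined for small $|s|$, with $r(0)=r_*$ and $u(s)=s\phi+o(s)$.

\section{The focal pencil of a hypersurface}\label{S:pencil}

Let $\Sigma$ be a hypersurface of $M$. For a constant $c>0$ we define the self-adjoint operator
\[
Q=Q_c:=S-c\id+\frac{\epsilon}{c}\,C=-\frac1c\bigl(c^2\id-cS-\epsilon C\bigr)
\]
on $T\Sigma$. For $\epsilon=1$ this is the pencil of \cite[Proposition~3.1]{DMR26}, up to the factor $-1/c$. Its trace is
\begin{equation}\label{E:trace}
\tr Q_c=H-h(c),\qquad h(c):=dc-\frac{\epsilon m}{c}.
\end{equation}
If $\epsilon=1$, then $h$ is an increasing bijection from $(0,\infty)$ to $\RR$. If $\epsilon=-1$, it is an increasing bijection from $(1,\infty)$ to $(d+m,\infty)$. We call $c$ \emph{admissible} if $c=\cot r$ with $r\in(0,\pi/2)$ in the first case, and $c=\coth r$ with $r>0$ in the second.

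\subsection{Focal points}
For $\KK=\CC$, the vanishing of $Q_c$ is the classical condition of $\eta$-umbilicity, cf.\ \cite{Ta75}. In general it has the following meaning.

\begin{proposition}\label{P:focal}
Let $c$ be admissible, with corresponding radius $r$. A closed hypersurface satisfies $Q_c\equiv0$ if and only if it is a geodesic sphere of radius $r$ with its outward normal.
\end{proposition}

\begin{proof}
Consider the map $\Phi(p)=\exp_p(-r\nu)$. Its differential sends $X\in T_p\Sigma$ to the value at $t=r$ of the Jacobi field along $t\mapsto\exp_p(-t\nu)$ with initial value $X$ and initial derivative $-SX$. In a parallel frame, and for $\epsilon=1$, this value is $(F-GS)X$, where
\[
F=\cos r\,P_{E_1}+\cos2r\,P_{E_4},\qquad G=\sin r\,P_{E_1}+\tfrac12\sin2r\,P_{E_4}.
\]
For $\epsilon=-1$ the trigonometric functions are replaced by the hyperbolic ones. In both cases $G$ is invertible and $G^{-1}F=c\id-\epsilon C/c$. Hence $d\Phi=-GQ_c$, and $Q_c\equiv0$ if and only if $\Phi$ is constant.

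This is the case for a geodesic sphere of radius $r$. Conversely, suppose that $\Phi$ is constant with value $o$. Since $r$ is smaller than the injectivity radius, $\Sigma$ is immersed in the sphere of radius $r$ about $o$, and $\nu$ points outwards. As $\Sigma$ is closed, the immersion is a covering map. It is a diffeomorphism because $d\geq3$.
\end{proof}

\subsection{The Codazzi equation for the pencil}
We introduce two tensors on $\Sigma$:
\[
T(X,Y,Z)=\langle(\nabla_XS)Y+\epsilon D_XY,Z\rangle,\qquad A(X,Y,Z)=\langle D_{QX}Y,Z\rangle .
\]
Both are symmetric in $Y$ and $Z$, and $A$ depends linearly on $Q$. Given an orthonormal basis $e_1,\dots,e_d$, we also set
\[
a=\sum_iD_{Qe_i}e_i,\qquad A^\dagger=\sum_{i,j,k}A_{ijk}A_{jik}=\sum_{i,j}\langle D_{Qe_i}e_j,D_{Qe_j}e_i\rangle .
\]

\begin{lemma}\label{L:Codazzi}
The tensor $T$ is totally symmetric, and
\[
\nabla Q=T+\frac\epsilon c\,A,\qquad \diver Q=\nabla H+\frac\epsilon c\,a .
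\]
\end{lemma}

\begin{proof}
Equation \eqref{E:Codazzi} says that $T$ is symmetric in $X$ and $Y$, so it is totally symmetric. We have $SX=QX+cX-\frac\epsilon cCX$, and $D_{CX}=0$ by Lemma~\ref{L:alg}(2). Hence \eqref{E:nablaC} gives
\[
\nabla_XQ=\nabla_XS+\frac\epsilon cD_{SX}=\bigl(\nabla_XS+\epsilon D_X\bigr)+\frac\epsilon cD_{QX},
\]
which is the first formula. Since $\tr D_X=0$, the trace of $T$ over its last two arguments is $\nabla H$. By symmetry, so is its trace over the first two. This gives the second formula.
\end{proof}

Let $Q^{1}$ and $Q^{4}$ denote the compressions of $Q$ to $E_1$ and $E_4$.

\begin{lemma}\label{L:error}
At every point of $\Sigma$,
\[
\frac13\bigl(|A|^2-A^\dagger\bigr)+\Bigl(1+\frac{2}{3m}\Bigr)|a|^2\leq m\bigl(|Q|^2-|Q^4|^2\bigr).
\]
\end{lemma}

\begin{proof}
We work in an orthonormal basis made of a basis $\{y_i\}$ of $E_1$ and the basis $\{z_\alpha\}$ of $E_4$. Put $b_\alpha=P_{E_1}Qz_\alpha$ and $|b|^2=\sum_\alpha|b_\alpha|^2$, so that
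\[
|Q|^2-|Q^4|^2=|Q^1|^2+2|b|^2 .
\]
By Lemma~\ref{L:alg}(2), we have $D_{Qy_i}=D_{Q^1y_i}$ and $D_{Qz_\alpha}=D_{b_\alpha}$, and therefore
\[
|A|^2=2m\bigl(|Q^1|^2+|b|^2\bigr).
\]
Since $J_\alpha$ is skew-adjoint, $\sum_iD_{Qy_i}y_i=\sum_\alpha\tr(J_\alpha Q^1)z_\alpha=0$. Thus
\[
a=\sum_\alpha J_\alpha b_\alpha,\qquad |a|^2\leq m|b|^2 .
\]

We now split the sum that defines $A^\dagger$ into three parts.
\begin{itemize}
\item The pairs $(y_i,y_j)$ contribute $\sum_\alpha\tr(J_\alpha Q^1J_\alpha Q^1)$. This is at least $-m|Q^1|^2$, by the Cauchy--Schwarz inequality.
\item The mixed pairs contribute nothing, because $D_{Qy_i}z_\alpha\in E_1$ and $D_{Qz_\alpha}y_i\in E_4$.
\item The pairs $(z_\alpha,z_\beta)$ contribute $\sum_{\alpha,\beta}\langle J_\beta b_\alpha,J_\alpha b_\beta\rangle$. For $\alpha\neq\beta$ the summand equals $-\langle J_\alpha b_\alpha,J_\beta b_\beta\rangle$, since $J_\alpha$ and $J_\beta$ anticommute. So this contribution is $2|b|^2-|a|^2$.
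\end{itemize}
It follows that $|A|^2-A^\dagger\leq3m|Q^1|^2+(2m-2)|b|^2+|a|^2$. The left-hand side in the statement is then at most
\[
m|Q^1|^2+\frac{2m-2}{3}|b|^2+\frac{4m+2}{3m}|a|^2\leq m|Q^1|^2+2m|b|^2 .\qedhere
\]
\end{proof}

\subsection{The integral inequality}

\begin{proposition}\label{P:main}
Let $\Sigma$ be a closed hypersurface of $M$, let $c>0$ and $Q=Q_c$. Then
\[
\int_\Sigma\Rc(Q)\leq\frac{m}{c^2}\int_\Sigma\bigl(|Q|^2-|Q^4|^2\bigr)+\frac{3m+2}{2}\int_\Sigma|\nabla H|^2 .
\]
\end{proposition}

\begin{proof}
Let $A^s_{ijk}=\frac13(A_{ijk}+A_{jki}+A_{kij})$. Since $A$ is symmetric in its last two indices, $A^s$ is its total symmetrization, and
\[
|A^s|^2=\langle A^s,A\rangle=\tfrac13\bigl(|A|^2+2A^\dagger\bigr).
\]
By Lemma~\ref{L:Codazzi}, $T$ is totally symmetric. Completing the square, we obtain
\begin{align*}
\sum_{i,j,k}\nabla_iQ_{jk}\nabla_jQ_{ik}
&=|T|^2+\frac{2\epsilon}{c}\langle T,A^s\rangle+\frac{A^\dagger}{c^2}\\
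&=\Bigl|T+\frac\epsilon cA^s\Bigr|^2+\frac{A^\dagger-|A^s|^2}{c^2}
\;\geq\;-\frac{|A|^2-A^\dagger}{3c^2}.
\end{align*}
On the other hand, Lemma~\ref{L:Codazzi} and Young's inequality give
\[
|\diver Q|^2\leq\Bigl(1+\frac{3m}{2}\Bigr)|\nabla H|^2+\Bigl(1+\frac{2}{3m}\Bigr)\frac{|a|^2}{c^2}.
\]
Insert these two estimates in Lemma~\ref{L:Bochner} and apply Lemma~\ref{L:error}.
\end{proof}

\begin{corollary}\label{C:general}
Let $\Sigma$ be a closed hypersurface of $M$ with constant mean curvature $H=h(c)$, where $c$ is admissible. If $\sec_\Sigma>m/(dc^2)$, then $\Sigma$ is a geodesic sphere.
\end{corollary}

\begin{proof}
By compactness, $\sec_\Sigma\geq\kappa$ for a constant $\kappa>m/(dc^2)$. By \eqref{E:trace}, $Q=Q_c$ is traceless. Then \eqref{E:lowerR} and Proposition~\ref{P:main} give $(\kappa d-m/c^2)\int_\Sigma|Q|^2\leq0$. So $Q\equiv0$, and Proposition~\ref{P:focal} applies.
\end{proof}

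\section{Hypersurfaces of constant mean curvature}\label{S:cmc}

\subsection{The projective spaces}
The following result contains part (a) of the Main Theorem, together with a quantitative form of it.

\begin{theorem}\label{T:proj}
Let $\Sigma$ be a closed hypersurface of $\KP^n$ with $\sec_\Sigma\geq1$, for instance a convex one.
\begin{enumerate}[\rm(a)]
\item Suppose that the average $\bar H$ of $H$ is positive, and define $c>0$ by $h(c)=\bar H$. Then
\[
\int_\Sigma\Bigl|S-c\id+\frac1cC\Bigr|^2\leq\frac{(3m+4)\,c}{2\bar H}\int_\Sigma|\nabla H|^2 .
\]
\item If $H$ is constant, then $\Sigma$ is a geodesic sphere of radius at most $\pi/4$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $Q=Q_c$, so that $\tr Q=H-\bar H$. By \eqref{E:lowerR} and Proposition~\ref{P:main},
\[
\Bigl(d-\frac{m}{c^2}\Bigr)\int_\Sigma|Q|^2\leq\int_\Sigma(H-\bar H)^2+\frac{3m+2}{2}\int_\Sigma|\nabla H|^2 .
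\]
The coefficient on the left is exactly $h(c)/c=\bar H/c$. The Ricci curvature of $\Sigma$ is at least $d-1$, so the first nonzero eigenvalue of its Laplacian is at least $d$, by Lichnerowicz's estimate. Therefore $\int_\Sigma(H-\bar H)^2\leq\int_\Sigma|\nabla H|^2$, and the inequality follows.

(b) Reversing the normal if necessary, we assume that $H\geq0$. Let $c>0$ satisfy $h(c)=H$, and let $Q=Q_c$. For unit vectors $z\in E_4$ and $y\in E_1$ we have $y\perp\ell(z)$, so \eqref{E:sec} and \eqref{E:Gauss} give
\begin{equation}\label{E:mixed}
\sec_\Sigma(z,y)=1+\langle Sz,z\rangle\langle Sy,y\rangle-\langle Sz,y\rangle^2 .
\end{equation}

We first rule out $H=0$. In that case $c^2=m/d<1$. Then \eqref{E:lowerR} and Proposition~\ref{P:main} give
\[
d\int_\Sigma|Q|^2\leq d\int_\Sigma\bigl(|Q|^2-|Q^4|^2\bigr),
\]
so $Q^4\equiv0$. This means that $\langle Sz,z\rangle=c-1/c<0$ for every unit $z\in E_4$. As $\tr S=0$, there is a unit $y\in E_1$ with $\langle Sy,y\rangle>0$. By \eqref{E:mixed} we get $\sec_\Sigma(z,y)<1$, contrary to the hypothesis.

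Thus $H>0$, and part (a) shows that $Q\equiv0$. By Proposition~\ref{P:focal}, $\Sigma$ is a geodesic sphere of radius $r$, where $\cot r=c$. On this sphere \eqref{E:mixed} reads $\sec_\Sigma(z,y)=1+(c-1/c)c=c^2$. Hence $c\geq1$, that is, $r\leq\pi/4$.
\end{proof}

Conversely, a geodesic sphere of radius $r\leq\pi/4$ has principal curvatures $\cot r$ and $2\cot2r$, so it is convex.

\begin{remark}\label{R:sharp}
The condition $\sec_\Sigma\geq1$ cannot be replaced by $\sec_\Sigma>0$. Indeed, the geodesic spheres of $\KP^n$ have positive sectional curvature, see \cite{BK78}. On the other hand, Bettiol, Lauret and Piccione \cite{BLP22} showed that other embedded hypersurfaces of constant mean curvature bifurcate from them along a sequence of radii tending to $\pi/2$. Close to the bifurcation, these hypersurfaces are still positively curved.
\end{remark}

\subsection{The hyperbolic spaces}
Here convexity gives no positive lower bound on $\sec_\Sigma$, and we need a stronger assumption. In estimating $\Rc(Q)$ we exploit the fact that only a few coordinate planes can have ambient curvature close to $-4$.

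\begin{theorem}\label{T:hyp}
Let $\Sigma$ be a closed hypersurface of $\KH^n$ with constant mean curvature. Suppose that all its principal curvatures are at least
\[
\lambda_0=\sqrt{1+\frac{4m+3}{d}} .
\]
Then $\Sigma$ is a geodesic sphere.
\end{theorem}

\begin{proof}
Since $d>m$, we have $H^2\geq d^2+(4m+3)d>(d+m)^2$. Hence $H=h(c)$ for some $c>1$, and $Q=Q_c$ is traceless.

At a point of $\Sigma$, let $e_1,\dots,e_d$ be an orthonormal basis with $Qe_i=\mu_ie_i$, and put $\beta_{ij}=|P_{\ell(e_i)}e_j|^2$. By Lemma~\ref{L:alg}(1), $(\beta_{ij})$ is a positive multiple of the Gram matrix of the projections $P_{\ell(e_i)}$. So it is symmetric and positive semidefinite. Moreover, $\sum_j\beta_{ij}\leq\dim\ell(e_i)=m+1$. Therefore
\[
\sum_{i<j}\beta_{ij}(\mu_i-\mu_j)^2=\sum_{i,j}\beta_{ij}\mu_i^2-\sum_{i,j}\beta_{ij}\mu_i\mu_j\leq(m+1)|Q|^2 .
\]
Equations \eqref{E:sec} and \eqref{E:Gauss} give $\sec_\Sigma(e_i,e_j)\geq\lambda_0^2-1-3\beta_{ij}$ for $i\neq j$, and thus
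\[
\Rc(Q)\geq\bigl(d(\lambda_0^2-1)-3(m+1)\bigr)|Q|^2=m|Q|^2 .
\]
By Proposition~\ref{P:main}, $m(1-c^{-2})\int_\Sigma|Q|^2\leq0$. Since $c>1$, we get $Q\equiv0$, and Proposition~\ref{P:focal} finishes the proof.
\end{proof}

Note that $\lambda_0<2$ in every case, and that $\lambda_0$ tends to $1$, the smallest principal curvature of a horosphere, as $n\to\infty$.

\section{Hypersurfaces of constant Gauss--Kronecker curvature}\label{S:gauss}

Throughout this section $M=\KP^n$. For $j\geq1$ put $\theta_j=2j(2j+d-1)$. Since $\theta_j-d+m\geq d+m+2>m$, the equation
\begin{equation}\label{E:rj}
\cos2r_j=\frac{m}{\theta_j-d+m}
\end{equation}
defines an increasing sequence $r_j\in(0,\pi/4)$, which tends to $\pi/4$. We shall prove:

\begin{theorem}\label{T:gauss}
For every $j\geq1$, the geodesic sphere of radius $r_j$ in $\KP^n$ is a $C^2$-limit of closed, embedded, strictly convex hypersurfaces that have constant Gauss--Kronecker curvature and are not geodesic spheres.
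\end{theorem}

We look for these hypersurfaces among radial graphs with enough symmetry to make the relevant eigenvalues simple. This is the strategy used for the mean curvature in \cite{BLP22}.

\subsection{Invariant radial graphs}\label{S:graphs}
Fix a point $o\in M$ and a $\KK$-line $\ell_0\subset T_oM$. Let $\sph$ be the unit sphere of $T_oM$, and let $\Gamma$ be the stabilizer of $\ell_0$ in the identity component of the isotropy group at $o$. Up to a finite kernel, $\Gamma$ is $\mathsf U(1)\times\mathsf U(n-1)$, $\mathsf{Sp}(1)\times\mathsf{Sp}(1)\times\mathsf{Sp}(n-1)$ or $\mathsf{Spin}(8)$. In each case it acts transitively on the product of the unit spheres of $\ell_0$ and $\ell_0^\perp$. So its orbits on $\sph$ are the level sets of $v\mapsto|P_{\ell_0}v|^2$. This has three consequences.
\begin{enumerate}
\item The group $\Gamma$ fixes no nonzero vector of $T_oM$. Hence $o$ is an isolated fixed point of $\Gamma$.
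\item By Lemma~\ref{L:alg}(1), the $\Gamma$-invariant functions on $\sph$ are constant on the Hopf fibres $\ell(v)\cap\sph$.
\item The $\Gamma$-invariant polynomials on $T_oM$ are generated by $|v|^2$ and $|P_{\ell_0}v|^2$. So there are no invariant spherical harmonics of odd degree, and those of degree $2j$ are the multiples of a single function $\phi_j$. It satisfies $\Delta_\sph\phi_j=-\theta_j\phi_j$.
\end{enumerate}

Let $\mathcal X$ and $\mathcal Y$ be the spaces of $\Gamma$-invariant functions in $C^{2,1/2}(\sph)$ and $C^{0,1/2}(\sph)$, respectively. For $r\in(0,\pi/4)$ and small $u\in\mathcal X$, the radial graph
\[
\Sigma_{r,u}=\bigl\{\exp_o\bigl((r+u(v))v\bigr):v\in\sph\bigr\}
\]
is a closed, embedded, strictly convex, $\Gamma$-invariant hypersurface. Let $S_{r,u}$ be its shape operator for the outward normal, and define
\[
\Psi(r,u)=\log\det S_{r,u}-\log\det S_{r,0}\in\mathcal Y .
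\]
The map $\Psi$ is smooth and $\Psi(r,0)=0$. Since $\det S_{r,0}$ is constant on $\sph$, the zeros of $\Psi$ give hypersurfaces of constant Gauss--Kronecker curvature.

\subsection{The linearized equation}

\begin{lemma}\label{L:lin}
The operator $L_r=\partial_u\Psi(r,0)$ is given by
\[
L_ru=-\frac{1}{\sin r\cos r}\Bigl(\Delta_\sph u+\Bigl(d-m+\frac{m}{\cos2r}\Bigr)u\Bigr).
\]
\end{lemma}

\begin{proof}
Under a normal variation with speed $u$, the shape operator varies by $-\nabla^2u-(S^2+R_\nu)u$, where $R_\nu=R(\cdot,\nu)\nu$. Hence
\[
L_ru=-\tr\bigl(S^{-1}\nabla^2u\bigr)-u\tr\bigl(S^{-1}(S^2+R_\nu)\bigr),
\]
computed on the geodesic sphere $\Sigma_{r,0}$. There $S$ equals $\cot r$ on $E_1$ and $2\cot2r$ on $E_4$. The operator $S^2+R_\nu$ equals $1/\sin^2r$ on $E_1$ and $4/\sin^22r$ on $E_4$. This gives
\[
\tr\bigl(S^{-1}(S^2+R_\nu)\bigr)=\frac{1}{\sin r\cos r}\Bigl(d-m+\frac{m}{\cos2r}\Bigr).
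\]

The metric of $\Sigma_{r,0}$ is obtained from that of $\sph$ by multiplying lengths by $\sin r$ on $E_1$ and by $\frac12\sin2r$ on $E_4$. For both metrics, the Hopf fibration is a Riemannian submersion with totally geodesic fibres tangent to $E_4$, and the two base metrics differ by the factor $\sin^2r$. By \S\ref{S:graphs}(2), $u$ is constant on the fibres. So $\nabla^2u$ vanishes on $E_4\times E_4$, and its trace over $E_1$ is $\Delta_\sph u/\sin^2r$. Therefore $\tr(S^{-1}\nabla^2u)=\Delta_\sph u/(\sin r\cos r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gauss}]
By Lemma~\ref{L:lin} and \eqref{E:rj}, the operator $L_{r_j}$ is a nonzero multiple of $\Delta_\sph+\theta_j$. By \S\ref{S:graphs}(3), its kernel in $\mathcal X$ is spanned by $\phi_j$. By Schauder theory, its range is the $L^2$-orthogonal complement of $\phi_j$ in $\mathcal Y$. Furthermore,
\[
\frac{d}{dr}\Big|_{r=r_j}L_r\phi_j=-\frac{4m}{\cos^22r_j}\,\phi_j ,
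\]
which does not belong to this range. The theorem recalled in \S\ref{S:CR} then provides zeros $(r(s),u(s))$ of $\Psi$ with $r(s)\to r_j$ and $u(s)=s\phi_j+o(s)$ as $s\to0$.

For small $s\neq0$, the hypersurface $\Sigma_s=\Sigma_{r(s),u(s)}$ is closed, embedded and strictly convex, and it has constant Gauss--Kronecker curvature. Strict convexity makes the equation $\Psi=0$ elliptic at $u(s)$, so $\Sigma_s$ is smooth.

Suppose that $\Sigma_s$ were a geodesic sphere for a sequence of nonzero values $s\to0$. Since $\Sigma_s\to\Sigma_{r_j,0}$ in $C^2$, the radii would tend to $r_j$ and the centres to $o$. The centres are fixed by $\Gamma$, so by \S\ref{S:graphs}(1) they would eventually be equal to $o$. Then $u(s)$ would be constant, which is impossible because $u(s)/s\to\phi_j$.
\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Sigma$ be a closed hypersurface of $\KP^n$ with constant mean curvature. If $\Sigma$ is convex, then $\sec_\Sigma\geq1$ by \eqref{E:sec} and \eqref{E:Gauss}. Under either hypothesis of part (a), Theorem~\ref{T:proj}(b) thus shows that $\Sigma$ is a geodesic sphere of radius at most $\pi/4$. Part (b) follows from Theorem~\ref{T:gauss}.
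\end{proof}

\end{document}
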